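\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\Cx}{\mathbb C^{\times}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
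\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\St}{\widetilde S}
\newcommand{\bG}{\bm{\Gamma}}
\newcommand{\RG}{\mathbb R\Gamma}
\newcommand{\Lo}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\module}{mod}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}

\title{Tautological bundles on minimal models\\
of Calabi--Yau 3-folds with a $\Cx$-action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study affine 3-folds with canonical singularities which carry a
volume form invariant under a non-trivial $\Cx$-action. No crepant
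resolution is assumed to exist. We show that such a 3-fold has a maximal
modification algebra, and that for every such algebra and every generic
stability parameter, the main component of the moduli space of
representations is a minimal model on which the tautological bundle is
tilting. This extends a theorem of Ishii and Ueda on dimer models from
toric 3-folds to 3-folds with a one-dimensional symmetry, and from smooth
to singular moduli spaces. The proof rests on a descent along a cyclic
quotient, and on a four-dimensional form of the theorem of Bridgeland,
King and Reid in which the bound on the fiber product is replaced by the
vanishing of an Euler form.
\end{abstract}

\section{Introduction}

A consistent dimer model determines a quiver with relations, whose path
algebra $\Gamma$ has as its center the coordinate ring of a Gorenstein
affine toric 3-fold. For a generic stability parameter $\theta$, the
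moduli space of representations of dimension $(1,\dots,1)$ is a crepant
resolution of this 3-fold. The main theorem of Ishii and Ueda \cite{IU}
says that its tautological bundle $\cV$ has two properties:
\begin{itemize}
\item[(T)] $\cV$ is a tilting bundle.
\item[(E)] The natural map $\Gamma\to\End(\cV)$ is bijective.
\end{itemize}
Every Gorenstein affine toric 3-fold arises in this way, and hence has a
non-commutative crepant resolution (NCCR) in the sense of Van den Bergh
\cite{V2}. Other proofs of this consequence are due to Broomhead
\cite{Br} and to \v Spenko and Van den Bergh \cite{SV}. Later work shows
that all projective crepant resolutions occur as moduli spaces
\cite{IU2}, and treats certain finite quotients of toric 3-folds
\cite{INU}. See \cite{V3,HN} for further constructions of NCCRs.

For any NCCR of a 3-fold, (T) and (E) hold on the main component of the
moduli space by the argument of Bridgeland, King and Reid \cite{BKR,V2}.
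Outside the toric case, however, there is usually no crepant resolution,
and therefore no NCCR. The geometric substitute is a \emph{minimal
model}, by which we mean a projective crepant birational morphism from a
variety with $\bQ$-factorial terminal singularities. The algebraic
substitute is due to Iyama and Wemyss \cite{IW1}. A reflexive module $M$
over a normal Gorenstein domain $R$ is \emph{modifying} if $\End_R(M)$ is
Cohen--Macaulay. It is \emph{maximal modifying} if, in addition, every
$N$ for which $M\oplus N$ is modifying belongs to $\add M$. In this case
$\End_R(M)$ is called a \emph{maximal modification algebra}. NCCRs of
3-folds are examples.

Iyama and Wemyss raised the problem of comparing the two substitutes
\cite{IW2}. They are derived equivalent when the fibers of the minimal
model have dimension at most one \cite{V1,IW2}. When there are
two-dimensional fibers, one has to construct the algebra by other means.
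Moreover the argument of \cite{BKR} does not apply to it, since its global
dimension is infinite in general.

We solve both problems under the following hypothesis:
\begin{itemize}
\item[$(*)$] $X=\Spec R$ is a normal complex affine 3-fold with canonical
singularities and a non-trivial $\Cx$-action, and $\omega_X$ is generated
by an invariant section $\Omega$.
\end{itemize}
A Gorenstein affine toric 3-fold has a two-dimensional torus of such
symmetries, whereas $(*)$ asks for one dimension only.

Let $M=\bigoplus_v M_v$ be a reflexive $R$-module such that the vector
$\alpha=(\rank M_v)_v$ is primitive, and put $\Gamma=\End_R(M)$. A
stability parameter $\theta$ with $\theta(\alpha)=0$ is \emph{generic} if
$\theta(\beta)\ne0$ for $0<\beta<\alpha$. We write $Y_\theta$ for the
irreducible component dominating $X$, with its reduced structure, of the
moduli space of $\theta$-stable $\Gamma$-modules of dimension $\alpha$.

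\begin{theorem}\label{th:main}
Assume $(*)$.
\begin{enumerate}
\item There is a maximal modifying $R$-module having $R$ as a direct
summand.
\item For every maximal modifying module $M=\bigoplus_vM_v$ with
primitive rank vector and every generic $\theta$, the morphism
$Y_\theta\to X$ is a minimal model, and its tautological bundle satisfies
\textup{(T)} and \textup{(E)}.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cr:main}
Under $(*)$, all minimal models of $X$ and all maximal modification
algebras of $R$ are derived equivalent.
\end{corollary}

The algebra of a consistent dimer model is an NCCR, and the assertion of
Theorem \ref{th:main} for this algebra is the theorem of Ishii and Ueda.
A simple case with a two-dimensional fiber and a singular minimal model
is
\begin{equation}\label{eq:example}
 X=\{xy=z^2,\ uv=x^2+y^5\}\subset\bC^5,
\end{equation}
where $u$ and $v$ have weights $1$ and $-1$; see Example \ref{ex:main}.

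The invariance of $\Omega$ cannot be omitted. The weighted homogeneous
hypersurface $x_0^4+x_1^3+x_2^3+x_3^3=0$ has a crepant resolution without
a tilting complex, by a result of Dao \cite{Da}; see \cite[\S2.1]{V3}. We
make no claim about the existence of NCCRs for toric varieties of higher
dimension, and unlike \cite{IU} we do use \cite{BKR}.

The proof has two main ingredients. The first produces the algebra.

\begin{theorem}\label{th:descent}
Assume $(*)$, with a faithful action. If $k$ is sufficiently divisible,
there is a graded modifying $R$-module, having $R$ as a direct summand,
which is maximal modifying over the invariant ring $R^{\mu_k}$.
\end{theorem}

The quotient $X/\mu_k$ has an explicit minimal model with a tilting
bundle. To return to $X$, we construct an order $\Lambda$ over $R$ whose
graded singularity category splits into blocks indexed by $\bZ$. The
degree shift permutes the blocks, so that a choice made in one block can
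be repeated periodically. The idea behind $\Lambda$ is to cut the torus of
a dimer model along a circle, as in the work of Fock and Marshakov
\cite{FM}. Table \ref{tb:dictionary} records the analogy, which is not used
in the proofs.

\begin{table}[t]
\centering
\begin{tabular}{c|c}
toric case & general case\\ \hline
projection of the polygon to a segment & the quotient $S=\Spec R^{\Cx}$\\
upper and lower boundary & divisors $D_\pm$ on partial resolutions of $S$\\
faces of the dimer model along a circle & the order $\Lambda$\\
$k$-fold cover of the real torus & the quotient $X/\mu_k$
\end{tabular}
\caption{Dimer models and $\Cx$-actions}
\label{tb:dictionary}
\end{table}

The second ingredient controls the moduli space. For finite-dimensional
modules over an NCCR, put
$\chi(V,V')=\sum_i(-1)^i\dim\Ext^i(V,V')$.

\begin{theorem}\label{th:fourfold}
Let $\bG=\End(\bigoplus_v\bm M_v)$ be an NCCR, with primitive rank vector,
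of a normal Gorenstein affine 4-fold $\bm X$. Let $x\in\bm X$ be a closed
point such that $\chi$ vanishes identically on modules supported at $x$.
Then for every generic $\theta$, the main component of the moduli space
is, over a neighborhood of $x$, a crepant resolution satisfying
\textup{(T)} and \textup{(E)}.
\end{theorem}

Some condition on $\chi$ is needed, as $\bC^4/\{\pm1\}$ shows. We apply
the theorem to a one-parameter deformation of $\Gamma$. Passing to a
smooth 4-fold is the device used by Chen \cite{Ch} for flops. In our
situation $\chi$ plays the role of Hochster's theta pairing in \cite{Da},
and it vanishes because minimal models are locally factorial.

Section \ref{sc:mma} collects known results on maximal modifying modules.
Section \ref{sc:fourfold} proves Theorem \ref{th:fourfold} and draws its
consequence for 3-folds. Section \ref{sc:action} describes the 3-folds
satisfying $(*)$, and Section \ref{sc:order} constructs $\Lambda$. The
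minimal model of $X/\mu_k$ and its deformation are built in Section
\ref{sc:quotient}. We prove Theorem \ref{th:descent} in Section
\ref{sc:descent}, descend the deformation in Section \ref{sc:smoothing},
and finish the proof of Theorem \ref{th:main} in Section \ref{sc:proof}.

\section{Maximal modifying modules}\label{sc:mma}

Modules are finitely generated, and Cohen--Macaulay (CM) means maximal
Cohen--Macaulay. A \emph{partial tilting module} is a module $T$ of
projective dimension at most one with $\Ext^1(T,T)=0$. It is
\emph{tilting} if it also generates the derived category.

Let $X=\Spec R$ be a Gorenstein affine variety with canonical
singularities. We use the following facts.
\begin{itemize}
\item[(F1)] For a non-zero reflexive module $M$ and $\Gamma=\End_R(M)$,
the functor $\Hom_R(M,-)$ is an equivalence from reflexive $R$-modules to
$\Gamma$-modules which are reflexive over $R$. One has
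$\Hom_R(\Gamma,R)\cong\Gamma$ as bimodules. If $M$ is modifying, it
follows that $\RHom_\Gamma(-,\Gamma)\cong\RHom_R(-,R)$. Over an NCCR, CM
modules are projective. See \cite[\S2]{IW1}.
\item[(F2)] Let $Y\to X$ be projective, birational and crepant with $Y$
normal, and let $\cT$ be a tilting bundle on $Y$. Then the reflexive hull
$M$ of $H^0(\cT)$ is modifying, $\End(\cT)=\End_R(M)$, and
$D^b\coh Y\cong D^b\module\End(\cT)$. This algebra is an NCCR if and only
if $Y$ is smooth. If $\dim X=3$ and $Y$ is a minimal model, then $M$ is
maximal modifying \cite[\S4]{IW2}.
\item[(F3)] Let $\dim X=3$ and let $M$ be maximal modifying. A reflexive
module $N$ is modifying (resp.\ maximal modifying) if and only if
$\Hom_R(M,N)$ is a partial tilting (resp.\ tilting) $\End_R(M)$-module
\cite[\S4]{IW1}.
\item[(F4)] In dimension three, minimal models exist and are connected by
flops \cite[Chapter 6]{KM}. Those of $X$ have isolated hypersurface
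singularities \cite[\S5.3]{KM} and are locally factorial
\cite[Lemma 5.1]{Ka}. They are $R$-linearly derived equivalent
\cite{Ch,V1}.
\end{itemize}

\begin{lemma}\label{lm:bongartz}
Let $\dim X=3$, and suppose that $R$ is $\bZ$-graded and has a graded
maximal modifying module $M$. Then every graded modifying module $N$ is a
summand of a graded maximal modifying module.
\end{lemma}

\begin{proof}
Put $\Gamma=\End_R(M)$ and $T=\Hom_R(M,N)$. Homogeneous generators of
$\Ext^1_\Gamma(T,\Gamma)$ define a graded extension
$0\to\Gamma\to T'\to\bigoplus_iT(n_i)\to0$. By Bongartz's argument
$T\oplus T'$ is tilting. It is reflexive, so (F1) and (F3) apply.
\end{proof}

\section{Tautological bundles on 4-folds and their hypersurfaces}
\label{sc:fourfold}

For the construction of the moduli spaces we refer to
\cite[\S\S6.2--6.3]{V2}. They are projective over the base and commute
with base change, and the main component is birational to the base.

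\begin{proof}[Proof of Theorem \ref{th:fourfold}]
Let $W$ be the main component, and let $V_w$ be the fiber of the
tautological bundle $\cV$ at a closed point $w$. We show that, after
shrinking $\bm X$,
\begin{equation}\label{eq:orth}
 \Ext^i_{\bG}(V_w,V_{w'})=0\qquad\text{for all $i$ and all $w\ne w'$}.
\end{equation}
This implies that $W$ is a crepant resolution and that $\cV$ induces a
derived equivalence, that is, (T) and (E). Indeed, this implication is
what the proof of \cite[Theorem 6.3.1]{V2}, following \cite[\S6]{BKR},
establishes; the hypothesis on $\dim W\times_{\bm X}W$ made there serves
only to obtain \eqref{eq:orth}.

Consider $Q=\cV^\vee\boxtimes^{\mathbb L}_{\bG}\cV$ on $W\times W$. Its
derived fiber at $(w,w')$ is dual to $\RHom_{\bG}(V_{w'},V_w)$. For
$w\ne w'$, the group $\Hom$ vanishes by stability and $\Ext^4$ vanishes by
Serre duality. Off the diagonal, $Q$ is therefore locally a complex of
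three vector bundles in consecutive degrees. By the intersection theorem
\cite[\S5]{BKR}, each irreducible component of its support there has
dimension at least $6$.

Since $W$ is an irreducible 4-fold, only finitely many fibers of
$W\to\bm X$ have dimension three. Shrink $\bm X$ so that the only possible
one is the fiber $F$ over $x$. Then $W\times_{\bm X}W$ has dimension at
most $5$ outside $F\times F$. Hence the support of $Q$ off the diagonal
is a union of sets $E\times E'$ with the diagonal removed, where $E$ and
$E'$ are three-dimensional components of $F$. It suffices to find a point
of each $E\times E'$ at which $Q$ vanishes.

Take four general members $H_1,\dots,H_4$ of a very ample linear system on
$W$. They have no common point on $F$, and after shrinking $\bm X$ they
have none at all. Let $\Sigma$ and $\Sigma'$ be resolutions of the
surfaces $H_1\cap H_2$ and $H_3\cap H_4$. Their images meet every
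three-dimensional component of $F$. Both are proper and generically finite
over their images in $\bm X$. The curves $C_i\subset\Sigma$ lying over $x$
thus have a negative definite intersection matrix, and so do the curves
$C'_j\subset\Sigma'$ lying over $x$.

The image of $\Sigma\times\Sigma'$ avoids the diagonal. The pull-back of
$Q$ to this smooth 4-fold is locally a complex of length two, and is exact
outside a subset of codimension at least two. By the acyclicity lemma it
is a shift of a sheaf $\cQ$, which is zero or of pure dimension two. Write
$\sum r_{ij}[C_i\times C'_j]$ for the cycle of $\cQ$. Riemann--Roch gives
\[
 \chi\bigl(\cQ\Lo\cO_{C_a\times C'_b}\bigr)
 =\sum_{i,j}r_{ij}\,(C_i\cdot C_a)(C'_j\cdot C'_b).
\]
Up to sign, the left-hand side is the Euler characteristic of
\[
 \RG(C_a,\cV^\vee)\Lo_{\bG}\RG(C'_b,\cV).
\]
This complex is dual to $\RHom_{\bG}$ between two complexes with
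finite-dimensional cohomology supported at $x$, so its Euler
characteristic is zero. Both intersection matrices are invertible, whence
all $r_{ij}$ vanish. Thus $\cQ=0$, which proves \eqref{eq:orth}.
\end{proof}

In the rest of this section, $X=\Spec R$ is any Gorenstein affine 3-fold
with canonical singularities, $M$ is modifying, and $\Gamma=\End_R(M)$.
Bold letters denote objects over a 4-fold.

\begin{definition}\label{df:smoothable}
The algebra $\Gamma$ is \emph{smoothable} at a closed point $x\in X$ if
there are a normal Gorenstein affine 4-fold $\bm X$, a function $\eps$ on
it, and an NCCR $\bG$ of $\bm X$, such that
\begin{itemize}
\item the scheme $X'=\{\eps=0\}$ is an \'etale neighborhood of $x$,
\item $\bG/\eps\bG$ is isomorphic over $X'$ to the pull-back of $\Gamma$,
and
\item $\chi$ vanishes on the $\bG$-modules supported at $x$.
\end{itemize}
\end{definition}

If $\Gamma$ has finite global dimension near $x$, then $\Gamma[\eps]$
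shows that it is smoothable there. We shall often replace $\bm X$ by an
\'etale neighborhood of $x$. This allows us to lift idempotents and
projective modules from $\Gamma$ to $\bG$, as can be done over the
henselization.

\begin{proposition}\label{pr:smoothable}
Suppose that $M=\bigoplus_vM_v$ has primitive rank vector and that
$\Gamma$ is smoothable at every closed point. Then for generic $\theta$,
the variety $Y_\theta$ is normal and crepant over $X$, and \textup{(T)}
and \textup{(E)} hold.
\end{proposition}

\begin{proof}
The assertions are \'etale local on $X$. Take $\bG$ as in Definition
\ref{df:smoothable} with $X'$ connected, lift the idempotents, and let
$W\to\bm X$ be the crepant resolution given by Theorem \ref{th:fourfold}.
Let $W_0\subset W$ be the divisor $\{\eps=0\}$. By inversion of adjunction
\cite[Theorem 5.50]{KM}, the pair $(\bm X,X')$ is plt near $X'$. Hence no
crepant exceptional divisor over $\bm X$ has its center in $X'$, and $W_0$
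is the strict transform of $X'$. The pair $(W,W_0)$ is plt as well, so
$W_0$ is normal \cite[Proposition 5.51]{KM}. It is crepant over $X'$ by
adjunction. Being an integral closed subscheme of the moduli space
dominating $X'$, it equals $Y_\theta\times_XX'$.

The restriction of a generator along a closed immersion is a generator.
Moreover $\RHom(\cV|_{W_0},\cV|_{W_0})$ is the cone of $\eps$ on $\bG$,
which is the pull-back of $\Gamma$.
\end{proof}

\begin{lemma}\label{lm:lift}
Let $\Gamma$ be smoothable at $x$, with $\bG=\End(\bm M)$. Let $N$ be a
modifying module such that $T=\Hom_R(M,N)$ is tilting. Then $\End_R(N)$ is
smoothable at $x$, by an NCCR $\End(\bm N)$ of an \'etale neighborhood of
$x$ in $\bm X$. A given direct sum decomposition of $N$ lifts to $\bm N$.
One has $\bm N\in\add\bm M$ locally at all but finitely many points of
$X'$.
\end{lemma}

\begin{proof}
Lift a projective resolution $0\to P_1\to P_0$ of each given summand of
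$T$ to a map of projective $\bG$-modules, and let $\bm T$ be the sum of
the cokernels. Near $x$ the lifted maps are injective, and $\eps$ is a
non-zero-divisor on $\bm T$. The cone of $\eps$ on $\RHom(\bm T,\bm T)$ is
$\End(T)$. By Nakayama's lemma, $\bm T$ is partial tilting near $x$ and
$\End(\bm T)/\eps=\End(T)$. After completion at $x$, it has as many
non-isomorphic indecomposable summands as $T$, and hence as many as $\bG$.
So it is tilting near $x$.

The reflexive module $T$ has finite projective dimension, and is therefore
projective outside a finite set. It follows that $\bm T$ is projective
along $X'$ outside this set, and in codimension two near $x$. As its
projective dimension is at most one, $\bm T$ is reflexive, say
$\bm T=\Hom(\bm M,\bm N)$. The algebra $\End(\bm N)=\End(\bm T)$ is CM
because its reduction is. The derived equivalence with $\bG$ gives finite
global dimension and the vanishing of $\chi$.
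\end{proof}

\section{3-folds with a volume-preserving $\Cx$-action}\label{sc:action}

From now on we assume $(*)$, and that the action is faithful. We recall
the description of $R$ by divisors on a surface, which is a special case
of \cite{AH}, and work out what $(*)$ adds to it.

Write $R=\bigoplus_{n\in\bZ}R_n\subset K[t^{\pm1}]$, where $K$ is the
field of invariant rational functions and $t$ has degree one. Then
$\Omega=\eta\wedge dt/t$ for a rational 2-form $\eta$ of $K$. If all
degrees were non-negative, the $t$-adic valuation would have a center on
$X$ and discrepancy $-1$. Thus negative degrees occur, and likewise
positive ones. Consequently $K$ is the fraction field of $A=R_0$, and
$S=\Spec A$ is a normal surface.

Let $X_+$ (resp.\ $X_-$) be the open set where some function of positive
(resp.\ negative) degree is non-zero. The complement of $X_+\cup X_-$ is
the fixed locus, which has dimension at most one. The geometric quotient
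of $X_\pm$ is the normal surface
$S_\pm=\Proj\bigoplus_{n\ge0}R_{\pm n}$, which is projective and
birational over $S$.

\begin{proposition}\label{pr:structure}
\mbox{}
\begin{enumerate}
\item The surfaces $S$ and $S_\pm$ have Du Val singularities, and $\eta$
generates their canonical sheaves. The minimal resolution $\St\to S$
factors through $S_\pm$.
\item There are ample integral Weil divisors $D_\pm$ on $S_\pm$ such that
\[
 X_\pm=\Spec_{S_\pm}\bigoplus_{n\in\bZ}\cO(nD_\pm)t^{\pm n},\qquad
 R_{\pm n}=H^0(\cO(nD_\pm))\,t^{\pm n}\quad(n\ge0).
\]
\item After pulling back to $\St$, the $\bQ$-divisor $G=-(D_++D_-)$ is
effective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\nu$ be a normalized divisorial valuation of $K$ with a center on
$S$, and put $a(\nu)=1+\operatorname{ord}_\nu\eta$. For a reduced fraction
$h=p/q$ with $q>0$, the formula
\[
 \nu_h\Bigl(\sum f_nt^n\Bigr)=q\min_n\bigl(\nu(f_n)+nh\bigr)
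\]
defines a normalized divisorial valuation of $K(t)$. It is monomial in $t$
and a uniformizer of $\nu$, so that
\begin{equation}\label{eq:disc}
 1+\operatorname{ord}_{\nu_h}\Omega=q\,a(\nu).
\end{equation}
It has a center on $X$ exactly when $h_+(\nu)\le h\le h_-(\nu)$, where
\[
 h_+(\nu)=\max_{n>0,\ ft^n\in R}\frac{-\nu(f)}n,\qquad
 h_-(\nu)=\min_{n>0,\ ft^{-n}\in R}\frac{\nu(f)}n .
\]
These numbers are rational by finite generation, and $h_+\le h_-$ since
$R_nR_{-n}\subset A$. As $X$ is canonical, \eqref{eq:disc} gives
$a(\nu)\ge1$.

Every invariant prime divisor of $X$ is of the form $\nu_h$, and
\eqref{eq:disc} forces $q=a(\nu)=1$ for it. Each curve $\nu$ on $S_\pm$ is
the image of such a divisor of $X_\pm$, for which $h=h_\pm(\nu)$. This
proves 1, and shows that
\[
 D_\pm=\pm\sum_{\nu\subset S_\pm}h_\pm(\nu)\,\nu
\]
is integral. The description of $X_\pm$ follows from normality.

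For sufficiently divisible $n$, the sheaf $\cO(nD_\pm)$ is the ample line
bundle generated by $R_{\pm n}t^{\mp n}$. Hence the coefficient of any
curve $\nu\subset\St$ in the pull-back of $D_\pm$ is $\pm h_\pm(\nu)$,
which gives 3. It also shows that an element of
$H^0(\cO(nD_\pm))t^{\pm n}$ with $n\ge0$ has no pole along an invariant
prime divisor of $X$, and so belongs to $R$.
\end{proof}

Let $X^\circ\subset X$ be the union of the preimages of the smooth loci of
$S_+$ and $S_-$. It is smooth, the action on it is free, and its
complement has dimension at most one.

For $m\ge1$ we write $R^{(m)}=\bigoplus_nR_{mn}$, graded by $n$. Fix $k$
such that $kD_+$ and $kD_-$ are Cartier and globally generated, and put
\[
 \bar R=R^{(k)},\qquad \bar X=\Spec\bar R=X/\mu_k .
\]
Since $X\to\bar X$ is \'etale in codimension one and $\Omega$ descends,
$\bar X$ is again Gorenstein and canonical.

\section{An order generated in degrees $0$ and $\pm1$}\label{sc:order}

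By \cite{V1}, there is a tilting bundle $\cE$ on $\St$ with $\cO$ as a
summand. Let $\Pi=\End(\cE)$, and let $e\in\Pi$ be the idempotent of this
summand. Then $\Pi$ is an NCCR of $A$, of global dimension two. Put
$\Pi_K=\Pi\otimes_AK$. For a sheaf of orders $\cB\subset\Pi_K$ on $S_\pm$
and a Weil divisor $D$, we denote by $\cB(D)\subset\Pi_K$ the reflexive
hull of $\cB\cdot\cO(D)$.

The next lemma is proved with a tilting ideal of $\Pi$, of the kind
studied in \cite{IR,BIRS}.

\begin{lemma}\label{lm:positive}
There are coherent reflexive orders $\cB_\pm\subset\Pi_K$ on $S_\pm$ with
the following properties:
\begin{enumerate}
\item $\cB_\pm$ is locally an NCCR, and is Azumaya on the smooth locus.
\item $\RG(\cB_\pm)=\Pi$, and
$\RG\colon D^b\coh\cB_\pm\to D^b\module\Pi$ is an equivalence.
\item $H^1(\cB_\pm(nD_\pm))=0$ for all $n\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat $S_+$ and write $D=D_+$. Let $p\colon\St\to S_+$ be the
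contraction and $\cA=p_*\mathcal End(\cE)$. Coherent cohomology on $S_+$
vanishes above degree one, and $R^1p_*\mathcal End(\cE)$ has finite
support. The Leray spectral sequence then shows that this sheaf is zero.
Thus $\cE$ is tilting over each affine open subset of $S_+$, and $\cA$ has
properties 1 and 2. The bimodules $\cA(nD)$ have depth two, so they are
locally projective and invertible. Put $\cF(n)=\cA(nD)\otimes_\cA\cF$.

Choose $n_0$ with $H^1(\cA(n))=0$ for $n\ge n_0$, and put
$F_n=H^0(\cA(n))$. Let $\mathsf T$ be the smallest class of $\Pi$-modules
that contains $F_n$ for $n\ge n_0$ and is closed under quotients and
extensions. The largest submodule $I\subset\Pi$ in $\mathsf T$ is a
two-sided ideal, and $\Hom(\mathsf T,\Pi/I)=0$. The quotient $\Pi/I$ has
finite length, since $F_n$ is locally isomorphic to $\Pi$ on the smooth
locus of $S$. Serre duality gives
\begin{equation}\label{eq:extproj}
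 \Ext^1(I,Z)=\Ext^2(\Pi/I,Z)=\Hom(Z,\Pi/I)^*=0\qquad(Z\in\mathsf T).
\end{equation}
In particular $I$ is partial tilting. Its endomorphisms are the right
multiplications by elements of $\Pi$, because $\Pi$ is reflexive and
$I=\Pi$ in codimension one. After completion at any closed point, $I$
therefore has as many non-isomorphic indecomposable summands as $\Pi$.
Hence $I$ is tilting.

The object $\cP=\cA\Lo_\Pi I$ is a sheaf, being the cone of a generically
injective map of locally projective modules. If $\cF$ is an $\cA$-module
of finite length, then $H^0(\cF)\in\mathsf T$. To see this, twist a
surjection $\cA^r\to\cF$ by a large multiple of $kD$ and take global
sections. So $\Ext^1(\cP,\cF)=0$ by \eqref{eq:extproj}, which means that
$\cP$ is locally projective. As it is a tilting object, it is a local
progenerator, and $\cB_+=\mathcal End_\cA(\cP)^{\mathrm{op}}\subset\Pi_K$
has properties 1 and 2.

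Fix $n\ge0$. The functor $\Phi(Z)=\Ext^1(\cP(-n),\cA\Lo_\Pi Z)$ on
$\Pi$-modules is right exact, again because cohomology on $S_+$ vanishes
above degree one. For $j\ge n_0$ we have
$\Phi(F_j)=\Ext^1(I,F_{j+n})=0$. Hence $\Phi$ vanishes on $\mathsf T$, and
$H^1(\cB_+(nD))=\Phi(I)=0$.
\end{proof}

Define $\Lambda=\bigoplus_{n\in\bZ}\Lambda_n\subset\Pi_K[t^{\pm1}]$ by
\[
 \Lambda_{\pm n}=H^0(\cB_\pm(nD_\pm))\,t^{\pm n}\qquad(n\ge0).
\]
For $n\ge0$ and $\cF\in D^b\coh\cB_\pm$, the natural map
\begin{equation}\label{eq:twist}
 \Lambda_{\pm n}\Lo_\Pi\RG(\cF)\longrightarrow
 \RG\bigl(\cB_\pm(nD_\pm)\otimes_{\cB_\pm}\cF\bigr)
\end{equation}
is an isomorphism, since it is one for the generator $\cB_\pm$. In
particular,
\begin{equation}\label{eq:mult}
 \Lambda_i\Lo_\Pi\Lambda_j\cong\Lambda_{i+j}\qquad\text{if } ij\ge0 .
\end{equation}
The products $\Lambda_1\Lambda_{-1}$ and $\Lambda_{-1}\Lambda_1$ lie in
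$\Pi$. This can be checked in codimension one on $S$, where
$\cB_\pm=\Pi$ and $D_++D_-\le0$. It follows that $\Lambda$ is a graded
$R$-algebra. It is finite over $R$ because $D_\pm$ is ample, and its
restriction to $X_\pm$ is $\bigoplus_{n\in\bZ}\cB_\pm(nD_\pm)t^{\pm n}$.
Hence it is Azumaya on $X^\circ$, with $e$ an idempotent of rank one.

\begin{proposition}\label{pr:CM}
The $R$-module $\Lambda$ is CM.
\end{proposition}

\begin{proof}
Over an open subset of $S_\pm$ on which $kD_\pm$ is principal, $\Lambda$
is a Laurent polynomial extension of the CM sheaf
$\bigoplus_{0\le j<k}\cB_\pm(jD_\pm)$. It remains to consider a fixed
point, with maximal ideal $\fm\subset R$. Put $\fn=\fm\cap A$. The fiber
of $X$ over $\fn$ does not meet $X_+\cap X_-$, so there is a triangle
\[
 \RG_\fm\Lambda\to\RG_\fn\Lambda\to
 \RG_\fn\RG(X_+,\Lambda)\oplus\RG_\fn\RG(X_-,\Lambda).
\]
In degree $n\ge0$, the map to the first summand is an isomorphism by Lemma
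\ref{lm:positive}. For the second summand we have
\[
 \RG(X_-,\Lambda)_n=\RHom_{\cB_-}(\cB_-(nD_-),\cB_-)
 =\RHom_\Pi(\Lambda_{-n},\Pi)=\RHom_A(\Lambda_{-n},A).
\]
By local duality on $A$, applying $\RG_\fn$ to this complex gives a module
placed in cohomological degree two. So $(\RG_\fm\Lambda)_n$ lies in
cohomological degree three. The case $n\le0$ is symmetric.
\end{proof}

Thus $e\Lambda e=R$, and $\Lambda=\End_R(\Lambda e)$ is the endomorphism
algebra of a modifying module. For $m\ge1$, the functor
\[
 \rho_m(L)=\bigoplus_{n\in\bZ}eL_{mn}
\]
is an equivalence from graded $\Lambda$-modules which are reflexive over
$R$ to graded reflexive $R^{(m)}$-modules. Indeed, reflexive modules are
determined by their restrictions to $X^\circ$ and $X^\circ/\mu_m$, where
the claim is Morita equivalence followed by descent. This functor takes
the shift $(m)$ to the shift $(1)$, with the convention $L(i)_n=L_{i+n}$.

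\section{A minimal model of the cyclic quotient}\label{sc:quotient}

We construct a minimal model of $\bar X$ together with a deformation whose
total space is smooth along the special fiber.

\subsection{A deformation of $X$}

Let $B_1,\dots,B_s$ be the components of $G$ which are not contracted in
$S$. Their multiplicities $m_1,\dots,m_s$ are integers. Each
$\cO_{\St}(B_l)$ is nef over $S$, and hence globally generated
\cite[Theorem 12.1]{Li}. Choose $\phi_l\in H^0(\cO_{\St}(B_l))\subset K$
which generates this sheaf at the singular points of $B_l$. On
$\bm S=\St\times\Spec\bC[\eps]$, the divisor
\[
 \bm B_l=\operatorname{div}(1+\eps\phi_l)+B_l\times\bA^1
\]
is effective, restricts to $B_l$, and is smooth along $\eps=0$. Put
$\psi=\prod_l(1+\eps\phi_l)^{m_l}$ and
\[
 \bm R=\bigoplus_{n\le0}R_n[\eps]\ \oplus\ \bigoplus_{n>0}\psi^nR_n[\eps].
\]
The coefficients of $\psi$ have poles bounded by $G$, so Proposition
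\ref{pr:structure} shows that $\bm R$ is a ring. It is finitely generated
and flat over $\bC[\eps]$, with $\bm R/\eps=R$. Put $\bm X=\Spec\bm R$ and
$\bar{\bm X}=\Spec\bar{\bm R}$, where $\bar{\bm R}=\bm R^{(k)}$. Both are
normal and Gorenstein near $\eps=0$.

\subsection{The minimal model}

Write $kG=G_1+\dots+G_N$ as a sum of prime divisors on $\St$, with
repetitions. Let $\bm G_j=\bm B_l$ if $G_j=B_l$, and
$\bm G_j=G_j\times\bA^1$ if $G_j$ is contracted in $S$. In both cases
$\bm G_j$ is smooth along $\eps=0$. Let $g_j$ be a local equation for it.

The sheaf of $\cO_{\bm S}$-algebras generated by $\bar{\bm R}$ is a direct
sum of globally generated line bundles. Its relative spectrum $\bm Z$ is
given locally over $\bm S$ by
\[
 uv=g_1\cdots g_N,
\]
where $u$ and $v$ generate the parts of degree $1$ and $-1$. It is closed
in $\St\times_S\bar{\bm X}$, and hence projective and birational over
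$\bar{\bm X}$. Let $f\colon\bar{\bm Y}\to\bm Z$ be the blow-up of the
product of the ideals $(u,g_1\cdots g_j)$ for $0\le j\le N$, and let
$\cL_j$ be the line bundle generated by the $j$-th ideal. Let $\bar Y$ be
the fiber of $\bar{\bm Y}$ over $\eps=0$.

Locally on $\bm S$, this is the base change along
$(g_j)\colon\bm S\to\bA^N$ of the standard small toric resolution of
$\{uv=z_1\cdots z_N\}$. That resolution is flat over $\bA^N$ and is covered
by the charts $\{u_jv_j=z_j\}$. Its central fiber is a chain of $N-1$
lines, and $\bigoplus_j\cL_j$ is its tilting bundle from \cite{V1}, up to
trivial summands. Therefore
\begin{equation}\label{eq:relative}
 \mathbb Rf_*\cO=\cO_{\bm Z},\qquad R^{>0}f_*(\cL_i^{-1}\otimes\cL_j)=0,
\end{equation}
and the $\cL_j$ generate the derived category locally over $\bm S$. If
$N=0$, then $\bar{\bm Y}=\bm Z$ is a $\Cx$-bundle and these statements are
trivial.

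\begin{proposition}\label{pr:quotient}
\mbox{}
\begin{enumerate}
\item $\bar Y\to\bar X$ is a minimal model, and
$\bar{\bm Y}\to\bar{\bm X}$ is a crepant resolution over a neighborhood of
$\bar X$.
\item $\bar{\bm Y}$ has an equivariant tilting bundle $\cT$ with $\cO$ as
a summand.
\item $M_0=H^0(\cT|_{\bar Y})$ is a graded maximal modifying
$\bar R$-module, and $\End(\cT)$ makes $\End_{\bar R}(M_0)$ smoothable at
every closed point.
\end{enumerate}
\end{proposition}

\begin{proof}
1. The charts $\{u_jv_j=g_j\}$ are smooth along $\eps=0$, and
$\Omega\wedge d\eps$ generates their canonical sheaves. Their special
fibers have isolated $cA$ singularities because $G_j$ is reduced. They are
locally factorial by Nagata's criterion: $u_j$ is prime because $G_j$ is
integral, and inverting it gives a smooth variety.

2. Let $H$ be the pull-back of an ample globally generated line bundle on
$\St$. It is ample on $\bm Z$. Quasi-coherent cohomology on $\bm Z$
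vanishes above degree one, since $\bm Z$ is affine over $\bm S$. Globally
generated sheaves on $\bm S$ have no $H^1$, so $H^1(\bm Z,H^n)=0$ for
$n\ge0$. For a large integer $m$, put
\[
 \cQ_{2j}=\cL_j\otimes H^{mj},\qquad \cQ_{2j+1}=\cL_j\otimes H^{mj+1}
 \qquad(0\le j\le N).
\]
By \eqref{eq:relative} and Serre vanishing,
\[
 \Ext^{\ge2}(\cQ_a,\cQ_b)=0\ \text{ for all }a,b,\qquad
 \Ext^1(\cQ_a,\cQ_b)=0\ \text{ for }a\le b .
\]
Two consecutive powers of $H$ generate the derived category of $\bm S$
\cite[Lemma 3.2.2]{V1}, so the $\cQ_a$ generate that of $\bar{\bm Y}$.

We remove the remaining $\Ext^1$ by universal extensions, as in
\cite{V1,HP}. Put $\cT_0=\cQ_0=\cO$. Given
$\cT_{<a}=\bigoplus_{b<a}\cT_b$, homogeneous generators of
$\Ext^1(\cQ_a,\cT_{<a})$ define an equivariant extension
\[
 0\to\bigoplus_i\cT_{<a}(n_i)\to\cT_a\to\cQ_a\to0 .
\]
By induction and the choice of the extension, $\Ext^1(\cT_{\le a},\cT_{<a})=0$.
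Since $\cT_{\le a}$ is filtered by the $\cQ_b$ with $b\le a$, also
$\Ext^1(\cT_{\le a},\cQ_a)=0$. Hence $\cT=\bigoplus_a\cT_a$ is tilting.

3. The restriction $\cT|_{\bar Y}$ is tilting with endomorphism algebra
$\End(\cT)/\eps$, so $M_0$ is maximal modifying by (F2). It remains to
show that $\chi_{\bar{\bm Y}}(\cO_Z,\cO_{Z'})=0$ for subvarieties $Z,Z'$
of a fiber of $\bar Y\to\bar X$. If $\dim Z\le1$, then
$\dim Z+\dim Z'<4$ and this follows from Riemann--Roch. If $\dim Z=2$,
then $Z$ is Cartier in $\bar Y$, so $\cO_Z$ is perfect there. For the
inclusion $i\colon\bar Y\to\bar{\bm Y}$, the complex
$\mathbb Li^*i_*\cO_Z$ has cohomology $\cO_Z$ in degrees $0$ and $-1$.
Adjunction gives
\[
 \chi_{\bar{\bm Y}}(\cO_Z,\cO_{Z'})
 =\chi_{\bar Y}(\cO_Z,\cO_{Z'})-\chi_{\bar Y}(\cO_Z,\cO_{Z'})=0. \qedhere
\]
\end{proof}

\begin{example}\label{ex:main}
For the 3-fold \eqref{eq:example}, $S$ is the $A_1$-singularity and one
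can take $k=1$. In the chart of $\St$ with coordinates $y$ and $s=z/y$,
one has $x^2+y^5=y^2(s^4+y^3)$. Thus $G=2C+B_1$, where $C$ is the
exceptional curve. The minimal model has one compact divisor, which is
ruled over $C$, and one singular point $uv=s^4+y^3$.
\end{example}

\section{Descent of maximal modifying modules}\label{sc:descent}

Let $\cD$ be the quotient of $D^b(\gr\Lambda)$ by the perfect complexes.
By (F1) and \cite{Bu}, it is the stable category of graded
$\Lambda$-modules which are CM over $R$. For such modules,
$\Hom_\cD(L,L'[1])=\Ext^1_{\gr\Lambda}(L,L')$.

\begin{proposition}\label{pr:blocks}
There is a completely orthogonal decomposition
$\cD=\bigoplus_{n\in\bZ}\cD_n$ into triangulated subcategories, with
$\cD_n(n)=\cD_0$.
\end{proposition}

\begin{proof}
For a finite interval $J=[a,b]\subset\bZ$, let $\Lambda_J$ be the matrix
algebra $(\Lambda_{i-j})_{i,j\in J}$, which is finite over $A$. The functor
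$\res_JZ=\bigoplus_{i\in J}Z_i$ has a derived left adjoint $\ind_J$, which
takes the columns of $\Lambda_J$ to the modules $\Lambda(-j)$ with
$j\in J$. Put $\tau_J=\ind_J\res_J$. Applying \eqref{eq:mult} to a
projective resolution of $\res_JZ$, we obtain
\begin{equation}\label{eq:tau}
 (\tau_JZ)_i=
 \begin{cases}
  \Lambda_{i-a}\Lo_\Pi Z_a& i\le a,\\
  Z_i& a\le i\le b,\\
  \Lambda_{i-b}\Lo_\Pi Z_b& i\ge b.
 \end{cases}
\end{equation}
Since $\Pi$ has finite global dimension, $\ind_J$ preserves bounded
complexes, and $\tau_{[c,c]}Z=\Lambda(-c)\Lo_\Pi Z_c$ is always perfect.
The functor $\res_J$ also preserves perfect complexes. Indeed, for $j>b$
one has $\res_J\Lambda(-j)=\res_J\Lambda(-b)\Lo_\Pi\Lambda_{b-j}$ by
\eqref{eq:mult}, and the case $j<a$ is similar. Hence the adjunction
passes to the quotients by perfect complexes.

Let $\cD_n$ be the essential image of $\ind_{[n,n+1]}$ in $\cD$. If $m<n$,
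then \eqref{eq:tau} shows that
$\res_{[m,m+1]}\tau_{[n,n+1]}Z=\res_{[m,m+1]}\tau_{[n,n]}Z$ is perfect.
For $m>n$ the same holds with $\tau_{[n+1,n+1]}$ on the right. By
adjunction, $\Hom(\cD_m,\cD_n)=0$ for $m\ne n$.

The part of large positive (resp.\ negative) degree of a graded module is
the cohomology of the twists of a coherent $\cB_+$-module (resp.\
$\cB_-$-module). Therefore \eqref{eq:twist} and \eqref{eq:tau} give
$\tau_{[a,b]}Z\cong Z$ for $a\ll0\ll b$. For $a\le c\le b$ there is a
triangle
\[
 \tau_{[c,c]}Z\to\tau_{[a,c]}Z\oplus\tau_{[c,b]}Z\to\tau_{[a,b]}Z .
\]
To see this, note that $\tau_{[c,c]}Z\to\tau_{[c,b]}Z$ and
$\tau_{[a,c]}Z\to\tau_{[a,b]}Z$ are isomorphisms in degrees $i\le c$, and
that the other two maps are isomorphisms in degrees $i\ge c$. The first
term vanishes in $\cD$, so
$Z\cong\bigoplus_{a\le n<b}\tau_{[n,n+1]}Z$ in $\cD$.
\end{proof}

Call $L,L'\in\cD$ \emph{compatible} if neither $\Hom_\cD(L,L'[1])$ nor
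$\Hom_\cD(L',L[1])$ has a non-zero $A$-submodule of finite length. Objects
in different blocks are compatible. Put
$P_m=\bigoplus_{0\le i<m}\Lambda(i)$.

\begin{lemma}\label{lm:compatible}
Let $L$ be a graded $\Lambda$-module which is reflexive over $R$. The
$R^{(m)}$-module $\rho_m(P_m\oplus L)$ is modifying if and only if $L$ is
CM and is compatible with $L(mn)$ for all $n\in\bZ$.
\end{lemma}

\begin{proof}
As an $R^{(m)}$-module, the endomorphism algebra is the direct sum of $m$
copies of $\Lambda$, of $L$, of $\Hom_R(L,R)$, and of
$E=\End_\Lambda(L)^{(m)}$. So we may assume that $L$ is CM, and must
decide when $E$ is. Take $0\to L'\to P\to L\to0$ with $P$ graded
projective. In the exact sequence
\[
 0\to E\to\Hom_\Lambda(P,L)^{(m)}\to\Hom_\Lambda(L',L)^{(m)}
 \to\Ext^1_\Lambda(L,L)^{(m)}\to0,
\]
the second module is CM, and the first and third are reflexive. Hence
$H^2_\fm(E)\cong H^0_\fm(\Ext^1_\Lambda(L,L)^{(m)})$ for each maximal ideal
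$\fm$ of $R^{(m)}$. By Proposition \ref{pr:blocks}, the module
$\Ext^1_\Lambda(L,L)$ lives in finitely many degrees, and so is finite
over $A$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:descent}]
By Proposition \ref{pr:quotient} and Lemmas \ref{lm:bongartz} and
\ref{lm:compatible}, there is a graded CM $\Lambda$-module $L$ such that
$\rho_k(P_k\oplus L)$ is maximal modifying over $\bar R$. Write
$L=\bigoplus_nL^n$ in $\cD$, with $L^n\in\cD_n$, and choose a CM module
$L_*$ representing
\[
 \bigoplus_jL^{kj}(kj)\in\cD_0 .
\]
It is compatible with itself.

Suppose that a CM module $L'\in\cD_0$ is compatible with itself and with
$L_*$. Then it is compatible with all $L'(kn)$ and $L(kn)$, so
$\rho_k(P_k\oplus L\oplus L')$ is modifying. By maximality, the identity
of $\rho_k(L')$ factors through a sum of copies of $\rho_k(P_k\oplus L)$.
Taking its degree zero part, we see that $L'$ is a summand of a finite sum
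of modules $(P_k\oplus L)(kn)$. Projection to $\cD_0$ gives
$L'\in\add L_*$ in $\cD$.

Put $M=\rho_1(\Lambda\oplus L_*)$. It has $e\Lambda e=R$ as a summand, and
is modifying by Lemma \ref{lm:compatible}. As an $\bar R$-module,
\[
 M=\rho_k\Bigl(P_k\oplus\bigoplus_{0\le i<k}L_*(i)\Bigr),
\]
which is modifying for the same reason. Lemma \ref{lm:bongartz} gives a
graded module $L''$ such that $M\oplus\rho_k(L'')$ is maximal modifying.
Each block component of $L''$, shifted into $\cD_0$, is compatible with
itself and with $L_*$, and so lies in $\add L_*$. Hence $L''$ is a summand
of a sum of shifts of $\Lambda\oplus L_*$. This means that
$\rho_k(L'')\in\add M$, so $M$ is maximal modifying over $\bar R$.
\end{proof}

\section{Descent of the smoothing}\label{sc:smoothing}

Let $M$ be the module just constructed, and put $\Gamma=\End_R(M)$. Since
$\mu_k$ acts freely in codimension one,
\[
 \bar\Gamma:=\End_{\bar R}(M)=\Gamma\rtimes\mu_k .
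\]
By (F3) and Proposition \ref{pr:quotient}, $\bar\Gamma$ is
$\bar R$-linearly derived equivalent to $\bar Y$. The singular points of
$\bar Y$ are isolated, hence fixed. Taking a skew group algebra does not
change the global dimension, so $\Gamma$ has finite global dimension away
from finitely many fixed points of $X$.

\begin{proposition}\label{pr:smoothing}
The algebra $\Gamma$ is smoothable at every closed point.
\end{proposition}

We need a standard depth argument.

\begin{lemma}\label{lm:depth}
Let $\bm E$ be a reflexive module over the local ring $(O,\fm)$ of a
closed point of a normal Gorenstein 4-fold, and let $0\ne\eps\in\fm$. An
isomorphism on the punctured spectrum between $\bm E/\eps$ and a CM
$O/\eps$-module extends to an isomorphism of modules.
\end{lemma}

\begin{proof}
We have $H^2_\fm(\bm E/\eps)=0$, so $\eps$ is surjective on
$H^2_\fm(\bm E)$. The latter is dual to $\Ext^2_O(\bm E,O)$, which has
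finite length by reflexivity. Hence $H^2_\fm(\bm E)=0$, and $\bm E/\eps$
has depth at least two.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:smoothing}]
It suffices to treat a fixed point $x$. It is the only point over its
image $\bar x\in\bar X$.

\medskip\noindent
\emph{Step 1. Triviality outside a finite set.}
At all but finitely many closed points of $\bar X$, the diagram
$\bm X\to\bar{\bm X}\leftarrow\bar{\bm Y}$ becomes a trivial deformation
over $\bC[[\eps]]$ after completing $\bar{\bm X}$ at that point. Over
$X_\pm/\mu_k$, this follows from $\bm R_{\ge0}\cong R_{\ge0}[\eps]$ and
$\bm R_{\le0}=R_{\le0}[\eps]$, since $\bar{\bm Y}$ is there the
$\Cx$-bundle of $kD_\pm$ over $\bm S$. Next take a fixed point at which
$S$ and the support of $G$ are smooth. A local equation $g$ of the relevant
$\bm B_l$ is part of a coordinate system relative to $\eps$. In these
coordinates $\bm X$ is $\{uv=g^{m_l}\}$, and $\bar{\bm Y}$ is the blow-up
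of the ideals $(u^k,g^j)$ on its quotient, neither of which involves
$\eps$.

Call a module \emph{constant} at such a point if its completion is the
base change of its reduction. A bundle without $\Ext^1$ has a unique formal
deformation, so $\bm M_0=H^0(\cT)$ is constant. By the Krull--Schmidt
theorem, so is every module in $\add\bm M_0$.

\medskip\noindent
\emph{Step 2. Two lifts of $M$.}
Apply Lemma \ref{lm:lift} to the $\bar R$-modules $M_0$ and $M$, with the
decomposition of $M$ by degree modulo $k$. Replace $\bar{\bm X}$ by the
resulting \'etale neighborhood of $\bar x$, and $\bm X$ by its pull-back.
We obtain an $\bar{\bm R}$-module $\bm M'$ such that $\End(\bm M')$ is an
NCCR with $\chi=0$ at $\bar x$. Since $\bar{\bm R}$ is a summand of
$\bm M_0$, the module $\bm M'$ is cut out of the lifted tilting module by
an idempotent. Hence $\bm M'/\eps=M$.

Let $\bm N\subset\bm M'$ be the summand lifting $N=\bigoplus_nM_{kn}$. We
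have $M=(R\otimes_{\bar R}N)^{**}$, and we define a $\mu_k$-equivariant
$\bm R$-module by
\[
 \bm M=(\bm R\otimes_{\bar{\bm R}}\bm N)^{**} .
\]
Shrink the neighborhood so that Step 1 and the last assertion of Lemma
\ref{lm:lift} apply at all closed points of the special fiber other than
$\bar x$. At those points $\bm N$ is constant, so both $\bm M$ and
$\bm M'$ are constant deformations of $M$. Formation of $\Hom$ between
them then commutes with reduction modulo $\eps$. Since $\Gamma$ and
$\bar\Gamma$ are CM, Lemma \ref{lm:depth} gives
\[
 \End_{\bm R}(\bm M)/\eps=\Gamma,\qquad
 \End_{\bar{\bm R}}(\bm M\oplus\bm M')/\eps=\End_{\bar R}(M\oplus M).
\]
By the second equality, the identity of $M$ lifts to maps in both
directions between $\bm M$ and $\bm M'$. Their composites are invertible
near $\bar x$, so $\bm M\cong\bm M'$ there.

\medskip\noindent
\emph{Step 3. Conclusion.}
The algebra $\bG=\End_{\bm R}(\bm M)$ is CM near $x$, since its reduction
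is. It has finite global dimension because
$\bG\rtimes\mu_k\cong\End(\bm M')$. The simple $\bG$-modules at $x$ are the
simple $\Gamma$-modules at $x$. There are finitely many, so their
isomorphism classes are fixed by the connected group $\Cx$, and hence by
$\mu_k$. For two of them, Frobenius reciprocity gives
\[
 0=\chi_{\bG\rtimes\mu_k}(\operatorname{Ind}V,\operatorname{Ind}V') =\sum_{\zeta\in\mu_k}\chi_{\bG}(V,\zeta^*V')=k\,\chi_{\bG}(V,V').
 \qedhere
\]
\end{proof}

\section{Proof of the derived equivalence}\label{sc:proof}

Propositions \ref{pr:smoothable} and \ref{pr:smoothing} give (T) and (E)
for $\Gamma$ on a crepant partial resolution. To show that this is a
minimal model, we compare ranks of Grothendieck groups.

The $\Cx$-action lifts to every projective crepant birational model of
$X$, because a connected group fixes the crepant valuations and acts
trivially on divisor classes.

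\begin{lemma}\label{lm:mckay}
For any minimal model $Y$ of $X$, the equivariant derived category
$D^b\coh^{\mu_k}Y$ is $\bar R$-linearly equivalent to
$D^b\module\bar\Gamma$.
\end{lemma}

\begin{proof}
We first describe $Y$ near a singular point $y$. This point is fixed, and
has an invariant affine neighborhood $\Spec R'$ by Sumihiro's theorem. Its
completed local ring is $\bC[[x_1,\dots,x_4]]/(f)$, where the $x_i\in R'$
have weights $w_1\ge\dots\ge w_4$ and $f$ has weight $d$. The invariance
of $\Omega$ means that $d=\sum w_i$. As in Section \ref{sc:action}, we
have $w_1>0>w_4$.

Since the singularity is isolated, $f$ contains monomials $x_1^ax_i$ and
$x_4^bx_j$ with $a,b\ge1$. Hence $aw_1+w_4\le d\le w_1+bw_4$. This forces
$a=b=1$, $d=w_1+w_4$ and $w_2=-w_3$. No smooth divisor passes through $y$,
as $Y$ is locally factorial and singular there. If $w_2>0$, then $f$ would
lie in $(x_1,x_2)$ or in $(x_3,x_4)$, according to the sign of $d$, and
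this would give such a divisor. So $w_2=w_3=0$. Likewise $d=0$, since
otherwise $f\in(x_1,x_4)$. The weights are thus $(1,0,0,-1)$ by
faithfulness, and $f$ contains $x_1x_4$. After shrinking, we conclude that
\[
 R'=A'[u,v]/(uv-g)
\]
with $A'=R'_0$ regular. By factoriality $u$ is prime, so we may assume
that $g$ is prime.

Let $Y^\sharp$ be the main component of the $\mu_k$-Hilbert scheme of $Y$.
Over the smooth locus of $Y$, it is a crepant resolution of the quotient,
and the universal cluster induces an equivalence \cite{BKR}. Near $y$, it
is the flat base change along $g\colon\Spec A'\to\bA^1$ of the minimal
resolution of $\bA^2/\mu_k$, mapped to $\bA^1$ by $uv$. So the universal
cluster induces an equivalence there as well. The charts $\{u_jv_j=g\}$
are terminal and locally factorial. Thus $Y^\sharp$ is a minimal model of
$\bar X$ with $D^b\coh Y^\sharp\cong D^b\coh^{\mu_k}Y$, and (F4) identifies
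this category with $D^b\coh\bar Y$.
\end{proof}

We write $G_0$ for the Grothendieck group of coherent sheaves tensored
with $\bC$, and $Y_x$ for the fiber of $Y\to X$ over a closed point $x$.

\begin{lemma}\label{lm:rank}
Let $g\colon Y\to Y'$ be a birational morphism of normal varieties which
are projective over $X$. If $G_0(Y_x)$ and $G_0(Y'_x)$ have the same finite
dimension, then $g$ is an isomorphism over a neighborhood of $x$.
\end{lemma}

\begin{proof}
The map $g_*\colon G_0(Y_x)\to G_0(Y'_x)$ is surjective because $g$ is
proper and surjective. Hence it is injective. If $g$ contracted a curve
$C\subset Y_x$, then for $p\in C$ the class
$[\cO_C]-\chi(\cO_C)[\cO_p]$ would lie in its kernel. This class is
non-zero, as one sees by pairing it with an ample line bundle. So $g$ is
finite over a neighborhood of $x$, and $Y'$ is normal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
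Let $M$ and $\Gamma$ be as in Section \ref{sc:smoothing}. Take a graded
decomposition $M=R\oplus M_1$ and a generic $\theta$. By Propositions
\ref{pr:smoothable} and \ref{pr:smoothing}, $Y'=Y_\theta$ is normal and
crepant over $X$, and its tautological bundle $\cV$ satisfies (T) and (E).
The grading makes $\cV$ equivariant. Let $g\colon Y\to Y'$ be a minimal
model of $Y'$, and hence of $X$. We claim that $g$ is an isomorphism.

Near a point of $X$ which is not fixed, $\Gamma$ has finite global
dimension, so $Y'$ is smooth and the claim holds there. Let $x$ be fixed,
and let $r$ be the number of simple $\Gamma$-modules at $x$. Then
$\dim G_0(Y'_x)=r$. These simple modules are $\Cx$-invariant and hence
gradable. It follows that $\bar\Gamma$ has $kr$ simple modules at $\bar x$,
and Lemma \ref{lm:mckay} gives $\dim G_0^{\mu_k}(Y_x)=kr$.

Consider $P=G_0^{\Cx}(Y_x)$ as a module over the representation ring
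$\bC[q^{\pm1}]$. The localization sequence for $Y_x\times\bA^1$, with
weight $m$ on $\bA^1$, gives $G_0^{\mu_m}(Y_x)=P/(q^m-1)P$. Therefore
\begin{equation}\label{eq:count}
 \sum_{\zeta\in\mu_k}\dim P/(q-\zeta)P=kr .
\end{equation}
The functor $\RG(g^*\cV\otimes-)$ maps $P$ to the complexified
Grothendieck group of finite-dimensional graded $\Gamma$-modules at $x$,
which is free of rank $r$ over $\bC[q^{\pm1}]$. Modulo $q-1$, this map is
the surjection $g_*$. Its image is thus free of rank $r$, and every term
in \eqref{eq:count} is at least $r$. So all the terms are equal to $r$.
The term with $\zeta=1$ gives $\dim G_0(Y_x)=r$, and the claim follows from
Lemma \ref{lm:rank}.

Thus $Y'$ is a minimal model. By (F2), $M$ is maximal modifying over $R$,
which proves 1. By (F4), every minimal model of $X$ is $R$-linearly derived
equivalent to $\Gamma$.

Now let $N=\bigoplus_vN_v$ be any maximal modifying module with primitive
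rank vector, and let $\theta$ be generic. By (F3) and Lemma \ref{lm:lift},
$\End_R(N)$ is $R$-linearly derived equivalent to $\Gamma$ and is
smoothable at every closed point. By Proposition \ref{pr:smoothable}, its
moduli space $Y_\theta$ is normal and crepant over $X$, and satisfies (T)
and (E). Let $Y\to Y_\theta$ be a minimal model. Both $Y$ and $Y_\theta$
are $R$-linearly derived equivalent to $\Gamma$. Comparing the
subcategories of objects supported over a closed point, we see that their
fibers have Grothendieck groups of the same finite dimension. Lemma
\ref{lm:rank} gives $Y=Y_\theta$, which proves 2.
\end{proof}

Corollary \ref{cr:main} follows from Theorem \ref{th:main} together with
(F3) and (F4).

\begin{thebibliography}{BIRS}

\bibitem[AH]{AH}
K.~Altmann and J.~Hausen,
\emph{Polyhedral divisors and algebraic torus actions},
Math. Ann. \textbf{334} (2006).

\bibitem[BKR]{BKR}
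T.~Bridgeland, A.~King and M.~Reid,
\emph{The McKay correspondence as an equivalence of derived categories},
J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[Br]{Br}
N.~Broomhead,
\emph{Dimer models and Calabi--Yau algebras},
Mem. Amer. Math. Soc. \textbf{215} (2012).

\bibitem[BIRS]{BIRS}
A.~B.~Buan, O.~Iyama, I.~Reiten and J.~Scott,
\emph{Cluster structures for 2-Calabi--Yau categories and unipotent groups},
Compos. Math. \textbf{145} (2009).

\bibitem[Bu]{Bu}
R.-O.~Buchweitz,
\emph{Maximal Cohen--Macaulay modules and Tate cohomology},
Math. Surveys Monogr. \textbf{262}, Amer. Math. Soc., 2021.

\bibitem[Ch]{Ch}
J.-C.~Chen,
\emph{Flops and equivalences of derived categories for threefolds with only
terminal Gorenstein singularities},
J. Differential Geom. \textbf{61} (2002).

\bibitem[Da]{Da}
H.~Dao,
\emph{Remarks on non-commutative crepant resolutions of complete
intersections},
Adv. Math. \textbf{224} (2010).

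\bibitem[FM]{FM}
V.~V.~Fock and A.~Marshakov,
\emph{Loop groups, clusters, dimers and integrable systems},
arXiv:1401.1606.

\bibitem[HN]{HN}
N.~Hanihara and Y.~Nakajima,
\emph{Non-commutative crepant resolutions via higher rank vector bundles},
arXiv:2611.35649.

\bibitem[HP]{HP}
L.~Hille and M.~Perling,
\emph{Tilting bundles on rational surfaces and quasi-hereditary algebras},
Ann. Inst. Fourier \textbf{64} (2014).

\bibitem[INU]{INU}
A.~Ishii, \'A.~Nolla and K.~Ueda,
\emph{Dimer models and group actions},
Math. Z. (2024).

\bibitem[IU1]{IU}
A.~Ishii and K.~Ueda,
\emph{Dimer models and the special McKay correspondence},
Geom. Topol. \textbf{19} (2015), arXiv:0905.0059.

\bibitem[IU2]{IU2}
A.~Ishii and K.~Ueda,
\emph{Dimer models and crepant resolutions},
arXiv:1303.4028.

\bibitem[IR]{IR}
O.~Iyama and I.~Reiten,
\emph{Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau
algebras},
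Amer. J. Math. \textbf{130} (2008).

\bibitem[IW1]{IW1}
O.~Iyama and M.~Wemyss,
\emph{Maximal modifications and Auslander--Reiten duality for non-isolated
singularities},
Invent. Math. \textbf{197} (2014).

\bibitem[IW2]{IW2}
O.~Iyama and M.~Wemyss,
\emph{Singular derived categories of $\bQ$-factorial terminalizations and
maximal modification algebras},
Adv. Math. \textbf{261} (2014).

\bibitem[Ka]{Ka}
Y.~Kawamata,
\emph{Crepant blowing-up of 3-dimensional canonical singularities and its
application to degenerations of surfaces},
Ann. of Math. \textbf{127} (1988).

\bibitem[KM]{KM}
J.~Koll\'ar and S.~Mori,
\emph{Birational geometry of algebraic varieties},
Cambridge Univ. Press, 1998.

\bibitem[Li]{Li}
J.~Lipman,
\emph{Rational singularities, with applications to algebraic surfaces and
unique factorization},
Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[\v SV]{SV}
\v S.~\v Spenko and M.~Van den Bergh,
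\emph{Non-commutative crepant resolutions for some toric singularities II},
arXiv:1707.08245.

\bibitem[V1]{V1}
M.~Van den Bergh,
\emph{Three-dimensional flops and noncommutative rings},
Duke Math. J. \textbf{122} (2004).

\bibitem[V2]{V2}
M.~Van den Bergh,
\emph{Non-commutative crepant resolutions},
in: The legacy of Niels Henrik Abel, Springer, 2004;
corrected version arXiv:math/0211064.

\bibitem[V3]{V3}
M.~Van den Bergh,
\emph{Non-commutative crepant resolutions, an overview},
arXiv:2207.09703.

\end{thebibliography}

\end{document}
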